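# Dynamic Controllability in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simple temporal network with uncertainty describes a plan in which the durations of some actions are chosen by an adversary and observed during execution. The network is dynamically controllable if the planner can always meet all timing constraints. For $n$ time-points, $m$ constraints and $k$ uncertain durations, the best known algorithms decide this in time $O(n^3)$ or $O(mn+k^2n+kn\log n)$. We give a deterministic algorithm that runs in time $(m+n)^{1+o(1)}$ for polynomially bounded integer weights, which is optimal up to the subpolynomial factor. For a controllable network it also returns a strategy of size $O(n)$, in which each time-point is governed by a single rule.

## 1 Introduction

**Planning model.** A *simple temporal network with uncertainty* (STNU) [16] is a standard model for temporal planning against an environment. It has two kinds of time-points:

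- *Executable* time-points are scheduled by the planner.
- *Contingent* time-points are scheduled by the environment. Each ends an action whose duration is only known to lie in an interval.

Upper bounds on differences of time-points specify which schedules are acceptable.

**Planning question.** A network is *dynamically controllable* if the planner can satisfy all constraints while using only the durations observed so far. This is the central algorithmic question for STNUs.

**Algorithmic study.** The fastest known algorithms run a separate backward search for each uncertain duration. Later searches use edges derived by earlier ones. With $k=\Theta(n)$, this takes cubic time on dense networks and at least quadratic time on sparse ones. To our knowledge, it was open whether either bound can be improved by a polynomial factor.

Chatterjee, Dvořák, Henzinger and Svozil [5] studied the same phenomenon for planning with $k$ target sets. They showed that $k$ searches are conditionally necessary for several problems, but not for sequential targets in Markov decision processes. There they collapse the end-components and then make one backward pass, settling a vertex with an extremal label whenever the pass would otherwise stall. Our algorithm resembles theirs in that it also collapses cycles and makes an extremal choice.

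**Previous results and our contributions.** Table 1 lists the known bounds. A later refinement [11] improves practical performance with the same worst-case bound as [3]. Our contributions are as follows.

1. *Structure.* We decide controllability by widening the uncertain intervals, always working on one that ends last. When a cycle of constraints blocks further widening, it either refutes controllability or can be collapsed. No constraints are ever added.
2. *Running time.* We implement this process in time $(m+n)^{1+o(1)}$.
3. *Strategies.* Every controllable network has a strategy in which each executable time-point either has a fixed time or reacts to one contingent time-point.

| Algorithm | Running time |
|---|---|
| Morris and Muscettola [15] | $O(n^5)$ |
| Morris [13] | $O(n^4)$ |
| Morris [14] | $O(n^3)$ |
| Cairo, Hunsberger and Rizzi [3] | $O(mn+k^2n+kn\log n)$ |
| **Theorem 1** | $\mathbf{(m+n)^{1+o(1)}}$ |

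*Table 1: Deciding dynamic controllability. The earlier bounds hold for arbitrary weights. Ours is for polynomially bounded integers.*

**Practical significance.** Our strategies take linear space and can be executed with $O(n)$ priority-queue operations. The checking algorithm relies on dynamic data structures with large overheads, so we make no claim about its speed in practice.

**Theoretical significance.** Without uncertainty, the problem is negative-cycle detection. Our result shows that adversarial durations and online observation do not raise the exponent. The authors of [5] ask for conditional lower bounds for other polynomial-time planning problems. For dynamic controllability with polynomially bounded weights, no polynomially superlinear bound can hold.

*Discussion related to other work.* Several ingredients are borrowed.

- Splitting a contingent time-point into an early and a late copy comes from strong controllability [16].
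- Our refutations are Morris's semi-reducible negative cycles [13].
- Alternating between changing a weight and contracting zero cycles follows Edmonds [8].
- The interior-point scheme follows [2, 6, 7], and [6] already detects cycles through large flow values.
- Our selection procedure is an algorithmic form of Ekeland's principle [9].

The new parts are the collapse rule for STNUs, the order that makes it correct, and a way to find that order without computing a schedule.

## 2 Preliminaries

*Networks.* An STNU has $n\ge2$ time-points, $m$ constraints $Y-X\le w$ between distinct time-points, and $k$ *links* $(A_j,\ell_j,u_j,C_j)$ with $0<\ell_j<u_j$. The $C_j$ are distinct and are the contingent time-points. All other time-points, including the $A_j$, are executable. We write $\Delta_j=u_j-\ell_j$.

*Strategies.* A *situation* is a vector $\omega\in\prod_j[\ell_j,u_j]$. A *strategy* $\sigma$ gives each situation a real schedule $\sigma_\omega$ with $\sigma_\omega(C_j)=\sigma_\omega(A_j)+\omega_j$. It is *valid* if all its schedules satisfy all constraints. The *history* at time $t$ is
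$$H_\omega(t)=\{(j,\omega_j):\sigma_\omega(C_j)\le t\}.$$
The strategy is *dynamic* if, for every executable $X$, the conditions $\sigma_\omega(X)=t$ and $H_\omega(t)=H_{\omega'}(t)$ imply $\sigma_{\omega'}(X)=t$. This is the usual semantics with instantaneous reaction [4, 13]. A network is *controllable* if it has a valid dynamic strategy.

**Lemma 1.** *Let $\sigma$ be dynamic, and let $\omega,\omega'$ differ only in that $\omega_j<\omega'_j$. Every time-point that $\sigma_\omega$ places strictly before $C_j$, in particular $A_j$, has the same time under $\sigma_{\omega'}$.*

*Proof.* Let $t$ be the first time at which one schedule places a time-point that the other places later. Suppose $t<\sigma_\omega(C_j)$.

If either schedule places some $C_h$ at time at most $t$, then $A_h$ occurs before $t$ and has the same time in both. We have $h\ne j$, since otherwise $\sigma_\omega(C_j)\le t$. Hence $C_h$ also has the same time in both. So the histories at $t$ agree, and therefore so do the executable time-points placed at $t$. This contradicts the choice of $t$. ∎

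*Graphs.* We write $\operatorname{dist}$ for directed distance. A *potential* is a function $y$ with $y(v')-y(v)\le w_e$ for every edge $e=(v,v')$. One exists if and only if there is no negative cycle. In that case, an edge is *tight* if it lies on a cycle of weight zero. Every potential satisfies tight edges with equality, so every walk of tight edges is a shortest walk.

*Relevant parameters.* All input numbers are integers of absolute value at most $W=n^{O(1)}$. Arithmetic operations have unit cost.

## 3 Basic Previous Results

Below, $M$ bounds the size of a graph. Weights, gradients, lengths and inverse lengths are polynomially bounded in $M$. All algorithms are deterministic.

*Basic result 1: Negative cycles.* In time $M^{1+o(1)}$ one can find a negative cycle or a potential in a graph with integer weights [1].

*Basic result 2: Refuting controllability.* Consider a two-sided infinite periodic walk $(X_t)$ on time-points, with three types of edges:

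- An *ordinary* edge $X\to Y$ of weight $w$, where $Y-X\le w$ holds in every schedule of every valid strategy.
- The *upper* edge $C_j\to A_j$ of link $j$, of weight $-u_j$.
- The *lower* edge $A_j\to C_j$ of link $j$, of weight $\ell_j$.

Assign *heights* $h_t$ so that $h_{t+1}-h_t$ is the weight of the edge between them. Suppose that a period has negative weight. If a lower edge enters position $t$, let $r(t)$ be the first later position with height below $h_t$.

The next lemma is the soundness part of Morris's characterization [13]. We include a proof because we also need it for links with $\ell_j=u_j$.

**Lemma 2.** *Suppose that whenever the lower edge of a link enters a position $t$, the edge entering $r(t)$ is not the upper edge of that link. Then the network is not controllable.*

*Proof.* Suppose that $\sigma$ is valid and dynamic. If the upper edge of a link $j$ enters position $r$, let $\Omega_r$ be the set of situations with $\omega_j=u_j$. Otherwise let $\Omega_r$ contain all situations. An interval $[s,r]$ *holds* in $\omega$ if $\sigma_\omega(X_r)-\sigma_\omega(X_s)\le h_r-h_s$.

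A *block* is a single ordinary or upper edge, or an interval $[t-1,r(t)]$ that starts with a lower edge. We show by induction on length that every block $[s,r]$ holds throughout $\Omega_r$. This is clear for single edges.

Consider a block $[t-1,r]$ that starts with the lower edge of $j$. All heights in $[t,r)$ are at least $h_t>h_r$. Hence $[t,r]$ splits, from left to right, into shorter blocks. We claim that $[t,s]$ holds in all situations for every block boundary $s<r$.

By the claim for the preceding boundary, $[t,s]$ holds throughout $\Omega_s$. So assume that the upper edge of a link $j'$ enters $s$, and take any $\omega$.

- If $X_t$ is not before $X_s=A_{j'}$, the inequality follows from $h_s\ge h_t$.
- Otherwise, raising $\omega_{j'}$ to $u_{j'}$ moves neither time-point, by Lemma 1, and leads into $\Omega_s$.

This proves the claim. Adding the last block, $[t,r]$ holds throughout $\Omega_r$.

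Now take $\omega\in\Omega_r$ and lower $\omega_j$ to $\ell_j$. By hypothesis, the new situation is still in $\Omega_r$. In it, $X_r$ strictly precedes $X_t=C_j$, and $X_r-A_j\le\ell_j+h_r-h_t$. By Lemma 1, both $X_r$ and $A_j$ have the same times in $\omega$. This completes the induction.

Finally, choose a position lower than all earlier positions. The period ending there splits into blocks, all of which hold in the situation $(u_j)_j$. Summing them shows that a period has nonnegative weight, a contradiction. ∎

*Basic result 3: Minimum-ratio cycles* [6]. There is a $\kappa=M^{-o(1)}$ and a data structure with parameters $q,\eta\in(0,1)$ as follows. It stores a multigraph whose edges have a length $\lambda_e>0$, a gradient $g_e$ and a flow $x_e$. It supports edge insertions, edge deletions, reading a flow value, and an operation Step. Write $\|f\|=\sum_e\lambda_e|f_e|$. Step does one of two things:

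- It reports correctly that every circulation $f$, with entries of either sign, satisfies $g\cdot f\ge-q\|f\|$.
- It adds to $x$ a circulation $f$ with $g\cdot f=-\kappa q\eta$ and $\|f\|\le\eta$. It then lists edges so that every unlisted edge has changed by at most $\eta/\lambda_e$ since it was last inserted or listed.

Initialization takes time $M^{1+o(1)}$. Operations take amortized time $M^{o(1)}$, including the listing.

*Basic result 4: Dynamic neighborhood covers* ([6], building on [12]). There is a $\beta=M^{o(1)}$, with $\beta\ge2$, such that the following holds for every radius $R$. For an undirected graph with edge lengths, under edge insertions and deletions, one can explicitly maintain a forest whose nodes are copies of vertices. Some copies are *marked*, and:

- Each forest edge is a copy of a graph edge or joins two copies of one vertex.
- Each vertex has at most $\beta$ marked copies.
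- Marked nodes of the same tree are at tree distance at most $\beta R$.
- For each vertex $v$, some tree contains a marked copy of every vertex within distance $R$ of $v$.

Initialization takes time $M^{1+o(1)}$, and updates take amortized time $M^{o(1)}$. The result is usually stated for bounded degree. The form above follows by replacing each vertex with a balanced binary tree of very short edges and retaining marks only on copies of its root.

## 4 Growing and Collapsing Links

### 4.1 Algorithm

*The split graph.* The graph $G$ has a vertex for each executable time-point. For each link $j$ it has a late vertex $c_j^+$, an early vertex $c_j^-$, and an integer *gap* $\gamma_j$, initially zero.

A constraint $Y-X\le w$ becomes an edge $X\to Y$ of weight $w$. Here a tail $C_j$ is replaced by $c_j^-$, and a head $C_j$ by $c_j^+$. Each link also has four *link edges*:
$$A_j\xrightarrow{\;u_j\;}c_j^+,\qquad c_j^+\xrightarrow{\;-u_j\;}A_j,\qquad c_j^+\xrightarrow{\;-\gamma_j\;}c_j^-,\qquad c_j^-\xrightarrow{\;-\ell_j\;}A_j .$$
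The second is the *return edge* and the third is the *gap edge* $\mathrm{gap}_j$. Informally, the graph accounts for the durations in $[u_j-\gamma_j,u_j]$.

A link is *open* if $\gamma_j<\Delta_j$ and *closed* otherwise. For an open link $i$, define
$$\operatorname{room}(i)=\min_{j\text{ open}}\operatorname{dist}(c_j^-,c_i^+)-\gamma_i .$$
The minimum includes $j=i$.

**Algorithm 1.** Reject if $G$ has a negative cycle. While some link is open, perform one of the following steps on an open link $i$. Accept when all links are closed.

- **Grow$(i,t)$** is admissible for an integer $1\le t\le\operatorname{room}(i)$. It increases $\gamma_i$ by $t$.
- **Collapse$(i)$** is admissible if $\operatorname{room}(i)\ge0$ and $\mathrm{gap}_i$ is tight. Let $Z$ be the set of vertices other than $c_i^\pm$ that are reachable from $c_i^-$ along tight edges without passing through $c_i^+$. Put $b(v)=\operatorname{dist}(c_i^-,v)$.
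  1. If $b(v)<0$ for some $v\in Z$, reject.
  2. Delete all tight edges with tail in $Z\cup\{c_i^-\}$.
  3. If a remaining edge has tail $v\in Z$, move that tail to $c_i^-$ and add $b(v)$ to the weight. If it has head $v\in Z$, move that head to $c_i^+$ and add $\gamma_i-b(v)$ to the weight.
  4. Remove $Z$. For each executable $v\in Z$, record the triple $(i,\gamma_i,b(v))$.

A link is *touched* from the moment it is first chosen for a step. Section 5 shows how to find admissible steps.

In a collapse, $Z$ lies in the same strongly connected component of tight edges as $c_i^+$ and $c_i^-$. Thus each $v\in Z$ has two simple tight paths:

- an *exit path* from $c_i^-$ to $v$, of weight $b(v)$;
- an *entry path* from $v$ to $c_i^+$, of weight $\gamma_i-b(v)$.

Their inner vertices lie in $Z$, because $c_i^-$ can be entered only from $c_i^+$.

For example, take a link $(A,1,10,C)$ and the requirement $C\le X\le C+1$. At gap $1$, the vertex $X$ lies on a zero cycle with $b(X)=1$. It is collapsed, and we will schedule it at $1+\min(A+9,C)$. If the requirement is instead $C-2\le X\le C-1$, then $b(X)=-1$ and the algorithm rejects.

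### 4.2 Correctness

**Proposition 1 (Correctness).** *Consider any run of Algorithm 1. If it rejects, the network is not controllable. If it accepts, let $y$ be a potential of the final graph. The following strategy is then valid and dynamic. An executable vertex $v$ of the final graph is scheduled at $y(v)$. An executable vertex with record $(i,\gamma,b)$ is scheduled at*
$$\sigma_\omega(v)=b+\sigma_\omega(A_i)+\min(u_i-\gamma,\ \omega_i). \tag{1}$$

We first establish the invariants of the loop and then treat the two outcomes.

**Lemma 3.** *The following statements hold before every step.*

1. *$G$ has integer weights and no negative cycle, and $0\le\gamma_j\le\Delta_j$ for all $j$.*
2. *Either link $j$ is closed and both $c_j^\pm$ have been removed, or $A_j$, $c_j^\pm$ and the four link edges are present. Only the gap and return edges leave $c_j^+$, and only the gap edge enters $c_j^-$.*
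3. *If $j$ is open and $h$ is present and touched, then $\operatorname{dist}(c_j^-,c_h^+)\ge\gamma_h$.*

*Moreover, a collapse that does not reject decreases no distance and removes no vertex of an open link.*

*Proof.* The statements hold initially.

Consider Grow$(i,t)$. The link edges give $\gamma_i+t\le\operatorname{dist}(c_i^-,c_i^+)\le\Delta_i$, which proves (1). Statement (2) is unaffected.

For (3), take a simple path from $c_j^-$ to $c_h^+$. If it avoids $\mathrm{gap}_i$, its weight is unchanged. The bound then follows from the old invariant, or from admissibility when $h=i$. If it uses $\mathrm{gap}_i$, the part up to $c_i^+$ weighs at least the new $\gamma_i$, which pays for the gap edge. The part from $c_i^-$ weighs at least $\gamma_h$, because $i$ was open before the step.

Now consider Collapse$(i)$. Every new edge stands for an old walk of the same weight, obtained by attaching exit and entry paths. So no distance decreases and no negative cycle appears. Together with admissibility, this proves (1) and (3).

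For (2), suppose that $j$ is open and $A_j\in Z$. Then
$$\operatorname{dist}(c_j^-,c_i^+)\le-\ell_j+\gamma_i-b(A_j)<\gamma_i,$$
contrary to $\operatorname{room}(i)\ge0$. In particular, $A_i\notin Z$.

For $j\ne i$, the zero cycle between $A_j$ and $c_j^+$ puts both or neither in $Z$. Also, $c_j^-\in Z$ implies $c_j^+\in Z$. Hence no vertex of an open link is in $Z$. For a closed link all four link edges are tight, so its three vertices are all in $Z$ or all outside it. Finally, moved edges only enter $c_i^+$ or leave $c_i^-$. ∎

**Lemma 4.** *If the run accepts, the strategy of Proposition 1 is valid and dynamic.*

*Proof.* When a vertex receives a record for link $i$, the vertex $A_i$ is still present. So (1) is a well-founded definition.

*Validity.* Fix $\omega$. Going backward through the run, we maintain values $p(v)$ on the present vertices with two properties:

- Every edge other than a return edge satisfies $p(v')-p(v)\le w(v,v')$.
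- Every present link satisfies
$$p(c_j^-)=p(A_j)+\min(u_j-\gamma_j,\omega_j),\qquad p(c_j^+)=p(c_j^-)+\gamma_j. \tag{2}$$

At the end of the run we take $p=y$. Equation (2) holds because the link edges of closed links are tight.

To undo a growth step, redefine $p(c_i^\pm)$ by (2) with the smaller gap. The value of $c_i^-$ does not decrease, and that of $c_i^+$ does not increase. So all edges leaving $c_i^-$ or entering $c_i^+$ remain satisfied. The gap edge holds with equality.

To undo a collapse, define for $v\in Z$
$$p(v)=p(c_i^-)+b(v)=p(c_i^+)-(\gamma_i-b(v)).$$
A moved edge is satisfied in its old position exactly when it is satisfied in its new one. The deleted edges hold with equality. This also gives (2) for the restored links, which are closed.

Values of executable vertices never change once defined, and they agree with (1). At the start of the run all gaps are zero, so $p(c_j^\pm)=p(A_j)+\omega_j$. Hence all constraints of the network hold.

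*Dynamicity.* Let $H_\omega(t)=H_{\omega'}(t)$. We show, by induction along (1), that every executable $v$ with $\sigma_\omega(v)\le t$ has the same time in $\omega'$. This is clear for vertices of the final graph.

Otherwise $b\ge0$ implies that $A_i$ occurs before $t$, so it has the same time in both situations. If $C_i$ has occurred by time $t$, then $\omega_i=\omega'_i$. If not, then $C_i$ is later than $t$ in both situations, while $\sigma_\omega(A_i)+u_i-\gamma\le t$. In that case the minimum in (1) is $u_i-\gamma$ in both. ∎

**Lemma 5.** *If the run rejects, the network is not controllable.*

*Proof.* A valid schedule for the situation $(u_j)_j$ gives a potential of the initial graph. This covers the initial test.

Suppose that Collapse$(i)$ rejects because $b(v)<0$. Let $\gamma_j^*$ be the current gaps, except that $\gamma_i^*=\gamma_i+1\le\Delta_i$. In all graphs of the run, give $\mathrm{gap}_j$ the weight $-\gamma_j^*$. This changes no entry or exit path of an earlier collapse, since these use gap edges of closed links only.

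We construct a periodic walk with negative period weight and assign heights as in Section 3. Each traversal of $\mathrm{gap}_j$ receives an additional *midpoint*, whose height is $u_j$ below the start of the traversal. We maintain the following property.

> $(*)$ After each traversal of the gap edge of a touched link $j$, and before the next visit to $c_j^+$, the walk reaches a vertex or midpoint strictly lower than the end of that traversal.

*The last graph.* One period consists of the exit path to $v$, the entry path from $v$, and $\mathrm{gap}_i$. It has weight $-1$. Start it at height zero, so that heights along the two paths are given by $b$.

Property $(*)$ holds for $i$ because of $v$. Suppose that one of the paths traverses the gap edge of another touched link $j$. Lemma 3(3) gives $b(c_j^-)=b(c_j^+)-\gamma_j\ge0$. Both paths are simple. So before returning to $c_j^+$, the walk reaches either $v$ or the next visit to $c_i^-$. Both have negative height.

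*Undoing a collapse.* Consider an earlier collapse of a link $h$, with set $Z$ and gap $\gamma$. By $(*)$, the walk uses no edge from $c_h^-$ directly to $c_h^+$. Restore each moved edge of the walk and insert the corresponding entry or exit path. All old points keep their heights. The inserted vertices lie in $Z$, so $(*)$ persists for the links that survived the collapse.

Now consider a traversal of $\mathrm{gap}_j$ inside an inserted path. That path is simple, so it does not return to $c_j^+$.

- *It is an entry path.* The traversal ends at most $\gamma$ below the following visit to $c_h^+$, because $b(c_j^-)\ge0$. The walk leaves $c_h^+$ by its return or gap edge, and so at once reaches a point $u_h>\gamma$ below $c_h^+$.
- *It is an exit path.* The traversal ends at least as high as the preceding visit to $c_h^-$. Property $(*)$ for $h$ supplies an old point that is strictly lower. This point precedes the next entry path, and hence the next visit to $Z$.

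Thus $(*)$ holds for the restored links too.

*The initial graph.* After undoing all collapses, restrict each link to the durations $[u_j-\gamma_j^*,u_j]$. If the original network is controllable, so is the restricted one.

Identify $c_j^\pm$ with $C_j$. Read each return edge as an upper edge. Read each gap edge as an upper edge followed by a lower edge, with the midpoint at $A_j$. All other edges are ordinary. Untouched links now have a fixed duration, so their upper and lower edges can be treated as ordinary as well.

The upper edge of $j$ is used only directly after a visit to $c_j^+$. Therefore $(*)$ gives the hypothesis of Lemma 2. ∎

Lemmas 4 and 5 prove Proposition 1.

## 5 Almost-Linear Implementation

If a potential $y$ were available, an open link maximizing $y(c_i^-)$ would have nonnegative room. Recomputing a potential after every step is too expensive. Instead, we maintain a circulation that implicitly describes a potential, and find a link that is approximately last in it.

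### 5.1 Algorithm

*Preprocessing.* Test the initial graph with Basic result 1. Then add an executable time-point $z$, with constraints $|X-z|\le L:=2nW$ for all other executable $X$.

Every cycle through $z$ initially weighs at least $2nW$. The minimum such weight drops by at most $t$ in Grow$(i,t)$, and does not drop in a collapse. Total growth is less than $nW$, so $z$ never lies on a zero cycle. The refutation in Lemma 5 therefore avoids $z$, and both answers remain correct for the original network.

The graph is now strongly connected and remains so. Let $M=O(m+n)$ bound its numbers of vertices and edges.

All weights remain polynomially bounded. Indeed, distances never fall below $-2ML$. This bounds $b(v)$ and $\gamma_i-b(v)$, which are distances with sum $\gamma_i$. Each end of an edge is moved at most $M$ times.

*The circulation.* Set
$$\tau=\frac1{16M^2},\qquad \varepsilon=\frac{\tau}{16M},\qquad \delta=\frac1L .$$
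We maintain a strictly positive circulation $x$ and measure progress by
$$\Phi=\sum_e w_ex_e+\sum_e\Big(\varepsilon x_e+\frac{\delta}{x_e}-\ln x_e\Big).$$
Every edge initially lies on a closed walk through $z$ with at most six edges. We start by sending $\delta$ units along one such walk for each edge. Then $\Phi=O(M\log M)$.

Let $\bar x_e$ be the flow on $e$ when it was last inserted or listed. We use Basic result 3 with
$$\lambda_e=\frac1{\bar x_e}+\frac{\delta}{\bar x_e^2},\qquad g_e=w_e+\varepsilon-\lambda_e,\qquad \eta=\frac{\kappa q}{10}.$$
The parameter $q=M^{-o(1)}$, with $q\le1/4$, is fixed in Lemma 7. We may assume $\kappa\le1$. Listed or modified edges are reinserted with their new values. Since $\lambda_e\bar x_e\ge1$, we have $|x_e-\bar x_e|\le\eta\bar x_e$ before each Step.

**Algorithm 2.** While some link is open:

1. Call Step until it reports that no sufficiently negative circulation exists.
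2. Select an open link $i$ by Lemma 7. Let $\lambda$ be the length of $\mathrm{gap}_i$.
3. If $\lambda>\tau$, perform Grow$(i,\lceil\lambda/8\rceil)$.
4. Otherwise perform Collapse$(i)$. Keep the flow on all surviving edges except $\mathrm{gap}_i$. Set its flow to the total flow leaving $c_i^-$.

In line 4, flow conservation holds at $c_i^-$ by construction, and at all vertices other than $c_i^\pm$ because their flows are unchanged. Hence it holds at $c_i^+$ too.

### 5.2 Running Time

**Proposition 2 (Running Time).** *Algorithm 2 performs only admissible steps and terminates in time $M^{1+o(1)}$.*

The following lemmas are applied by induction over the run. Lemma 9 keeps all lengths polynomially bounded above and below.

**Lemma 6.** *After line 1 there is a function $y$ such that every edge $e=(v,v')$ satisfies*
$$|g_e-(y(v')-y(v))|\le q\lambda_e. \tag{3}$$
*Moreover, $e$ is tight if and only if $\lambda_e\le\tau$.*

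*Proof.* Give $e$ the weight $g_e+q\lambda_e$ forward and $-g_e+q\lambda_e$ backward. The report of Step says that this graph has no negative cycle. Any potential of it satisfies (3).

Define the *slack* $s_e=w_e+\varepsilon+y(v)-y(v')$. By (3),
$$\tfrac34\lambda_e\le s_e\le\tfrac54\lambda_e .$$
The slacks on a simple zero cycle sum to at most $\varepsilon M$. Thus a tight edge has $\lambda_e\le2\varepsilon M\le\tau$.

Conversely, $\lambda_e\le\tau$ implies $x_e\ge1/(2\tau)$. The circulation decomposes into at most $M$ simple cycles. So some simple cycle through $e$ has flow at least $1/(2\tau M)$ on every edge. Each of these edges has $\bar x\ge1/(4\tau M)\ge\delta$, and hence length at most $8\tau M$. The cycle weighs at most its total slack, which is at most $10\tau M^2<1$. Its weight is a nonnegative integer and is therefore zero. ∎

The algorithm does not know $y$. Let $d$ denote distance with respect to $\lambda$, ignoring edge directions.

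**Lemma 7.** *For a suitable $q=M^{-o(1)}$, with amortized time $M^{o(1)}$ per graph update, line 2 can find in time $M^{o(1)}$ an open link $i$ such that*
$$y(c_j^-)-y(c_i^-)\le\tfrac12\,d(c_i^-,c_j^-)\qquad\text{for all open }j. \tag{4}$$

*Proof.* Call the early vertices of open links *terminals*. Put
$$K=\max\big(2\beta,\ 2^{\sqrt{\log M\log\beta}}\big),\qquad R_r=R_0K^{-r}\quad(0\le r\le D).$$
Here $R_0=M^{O(1)}$ is at least twice any possible distance, and $D=O(\log M/\log K)$ makes $R_D$ smaller than any possible length. Define
$$q=\frac1{16K\beta(16\beta)^D},\qquad \theta_r=2q\beta(16\beta)^r .$$
Then $K$, $D$ and $1/q$ are $M^{o(1)}$, and $\theta_r\le1/(8K)$.

*Estimates.* Maintain a cover from Basic result 4 for each radius $R_r$. Label each copy of an edge by its gradient, with the sign determined by the direction of traversal. Other forest edges have label zero. By (3), the label sum between two marked nodes of a tree estimates their difference in $y$ with error at most $q\beta R_r$.

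Euler-tour trees [10] with range addition maintain these sums, up to one additive constant per tree. They also maintain the maximum over marked terminal copies. Thus, given a terminal $v$, we can inspect its at most $\beta$ trees and find a terminal $v'$ with the largest estimated gain over $v$. We have $d(v,v')\le\beta R_r$, and all terminals within distance $R_r$ of $v$ are considered.

*Search.* Start at any terminal. For $r=0,\dots,D$, repeatedly move to the terminal of largest estimated gain, as long as that estimate exceeds $\theta_rR_r$. Each move increases $y$ by more than $\theta_rR_r/2$. Let $v_r$ be the terminal at which level $r$ stops. Then
$$y(v)\le y(v_r)+2\theta_rR_r\qquad\text{for every terminal }v\text{ with }d(v_r,v)\le R_r. \tag{5}$$

Level $0$ makes at most three moves, since its first move comes within $\theta_0R_0$ of the maximum of $y$ over all terminals.

Consider the first $a\le K/\beta$ moves of level $r+1$. They stay within distance $a\beta R_{r+1}\le R_r$ of $v_r$. By (5),
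$$a\,\theta_{r+1}R_{r+1}/2\le2\theta_rR_r,$$
so $a\le K/(4\beta)$. Since $K/(4\beta)+1\le K/\beta$, the entire level makes at most $K/(4\beta)$ moves. This proves the time bound. It also gives $d(v_r,v_{r+1})\le R_r/4$, and therefore $d(v_r,v_D)\le R_r/2$.

*Result.* Return the link of $v_D$. For another terminal $v$, take the largest $r$ with $d(v_D,v)\le R_r/2$. Then $r<D$ and $d(v_D,v)>R_r/(2K)$. Moreover, $d(v_r,v)\le R_r$. Moves only increase $y$, so (5) yields
$$y(v)-y(v_D)\le2\theta_rR_r\le4K\theta_r\,d(v_D,v)\le\tfrac12d(v_D,v).\qquad∎$$

**Lemma 8.** *The steps in lines 3 and 4 are admissible.*

*Proof.* Let $j$ be open, and let $\pi$ be a simple path from $c_j^-$ to $c_i^+$. Append $\mathrm{gap}_i$ to obtain a walk $\pi'$ with at most $M$ edges. Summing slacks along $\pi'$ gives
$$w(\pi)-\gamma_i\ge y(c_i^-)-y(c_j^-)+s(\pi')-\varepsilon M .$$
By (4), the difference in $y$ is at least $-\lambda(\pi')/2$. Also $s(\pi')\ge3\lambda(\pi')/4$ and $\lambda(\pi')\ge\lambda$. Hence
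$$\operatorname{room}(i)\ge\lambda/4-\tau/16 .$$
The room is an integer. If $\lambda>\tau$, it is at least $\lceil\lambda/8\rceil$. Otherwise it is at least zero, and $\mathrm{gap}_i$ is tight by Lemma 6. ∎

**Lemma 9.** *Algorithm 2 makes $O(M\log M)$ growth steps, at most $M$ collapses, and $M^{1+o(1)}$ calls to Step. All flows and lengths stay between $M^{-O(1)}$ and $M^{O(1)}$.*

*Proof.* The first sum in $\Phi$ is nonnegative, because $G$ has no negative cycle. Every term of the second sum is at least $1+\ln\varepsilon$. Thus $\Phi\ge-O(M\log M)$. We examine the three ways in which $\Phi$ changes.

*A successful Step.* Along the segment from $x$ to $x+f$, every coordinate is within a factor $1\pm2\eta$ of $\bar x_e$. In particular, it stays positive. Since $\eta\le1/20$, the partial derivative of $\Phi$ differs from $g_e$ by at most $5\eta\lambda_e$. So the change in $\Phi$ is at most
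$$-\kappa q\eta+5\eta^2=-\kappa q\eta/2=-M^{-o(1)}.$$

*A growth step.* Here $\Phi$ decreases by at least $(\lambda/8)\,x_{\mathrm{gap}_i}\ge1/16$.

*A collapse.* Extend $b$ by $b(c_i^-)=0$, $b(c_i^+)=\gamma_i$, and zero outside $Z\cup\{c_i^\pm\}$. Consider the reduced weights $w(v,v')+b(v)-b(v')$. They are unchanged when an edge is moved, and they vanish on $\mathrm{gap}_i$ and the deleted edges. A circulation has the same cost under reduced and original weights. So the first sum in $\Phi$ is unchanged.

Removing a term from the second sum increases it by at most $O(\log M)$. It remains to bound the new term of $\mathrm{gap}_i$.

All surviving edges out of $c_i^-$ were non-tight. Each had length greater than $\tau$, and hence carries flow at most $4/\tau$. One of them is the link edge to $A_i$. It lies on a three-edge cycle of weight at most $W$, so its length is at most $4W$ and its flow is at least $\delta/2$. The new flow on $\mathrm{gap}_i$ is therefore in $[\delta/2,\,4M/\tau]$, and its term is $O(\log M)$.

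Every collapse that does not reject deletes an edge. Thus all increases of $\Phi$ sum to $O(M\log M)$, which gives the bounds on the numbers of operations. It also gives $\Phi=O(M\log M)$ throughout. Consequently $\varepsilon x_e-\ln x_e$ and $\delta/x_e$ are $O(M\log M)$ for each edge, which bounds flows and lengths. ∎

**Lemma 10.** *All collapses can be carried out with $O(M\log M)$ elementary and data-structure operations in total.*

*Proof.* Each vertex keeps a list of its outgoing edges of length at most $\tau$. By Lemma 6, a search through these lists finds $Z$ and $b$. Every edge examined is then deleted, unless the run ends.

The new flow on $\mathrm{gap}_i$ is the total old outflow of $Z\cup\{c_i^-\}$ minus the flow on the deleted edges. The outflow of an early vertex equals the flow on its gap edge. A late vertex has two outgoing edges. An executable vertex never gains edges, so its edges can be scanned when it is removed.

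To move edges efficiently, store the weights as $w(v,v')+\varphi(v)-\varphi(v')$, with an offset $\varphi$ for each vertex. This does not change the gradient of any circulation. In Lemma 7, we correct the stored value of each terminal by its offset.

Among the late vertices of $Z\cup\{c_i^+\}$, reuse as the new $c_i^+$ the one whose group has received the most edge heads so far. All its incoming weights change by the same amount, which is absorbed in its offset. Move the other heads individually. Treat tails and early vertices symmetrically, and reinsert the link edges of $i$.

An edge end leaves an executable vertex at most once. Afterwards, it is moved individually only when the size of its group at least doubles. This gives $O(M\log M)$ moves. ∎

Each operation counted in Lemmas 9 and 10 has amortized cost $M^{o(1)}$, including selection and updates to the covers. Together with Lemma 8, this proves Proposition 2.

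On acceptance, one more application of Basic result 1 gives the potential required by Proposition 1. We obtain our main result.

**Theorem 1.** *Dynamic controllability of an STNU with $n$ time-points, $m$ constraints and polynomially bounded integer weights can be decided deterministically in time $(m+n)^{1+o(1)}$. If the network is controllable, a valid dynamic strategy of size $O(n)$ can be computed within the same time.*

## 6 Discussion and Conclusion

We have shown that dynamic controllability has almost-linear complexity, regardless of the number of links. The saving comes from collapsing the time-points that must react to an observation, so that later work never searches through them again.

**Remark 1.** The refuting walk in Lemma 5 can have exponential length, since each undone collapse inserts both entry and exit paths. The algorithm never constructs it.

Two questions remain open. The first is whether a practical algorithm can choose the steps of Algorithm 1 in near-linear time. The second concerns arbitrary real weights, for which our running-time analysis does not apply.

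## References

1. J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
2. J. van den Brand, Y. P. Liu, A. Sidford. Dynamic maxflow via dynamic interior point methods. STOC 2023.
3. M. Cairo, L. Hunsberger, R. Rizzi. Faster dynamic controllability checking for simple temporal networks with uncertainty. TIME 2018.
4. M. Cairo, R. Rizzi. Dynamic controllability made simple. TIME 2017.
5. K. Chatterjee, W. Dvořák, M. Henzinger, A. Svozil. Algorithms and conditional lower bounds for planning problems. ICAPS 2018. arXiv:1804.07031.
6. L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, s-t shortest path, and minimum-cost flow. STOC 2024.
7. L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
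8. J. Edmonds. Optimum branchings. J. Res. Nat. Bur. Standards 71B, 1967.
9. I. Ekeland. On the variational principle. J. Math. Anal. Appl. 47, 1974.
10. M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. J. ACM 46, 1999.
11. L. Hunsberger, R. Posenato. Speeding up the RUL⁻ dynamic-controllability-checking algorithm for simple temporal networks with uncertainty. AAAI 2022.
12. R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.
13. P. Morris. A structural characterization of temporal dynamic controllability. CP 2006.
14. P. Morris. Dynamic controllability and dispatchability relationships. CPAIOR 2014.
15. P. Morris, N. Muscettola. Temporal dynamic controllability revisited. AAAI 2005.
16. T. Vidal, H. Fargier. Handling contingency in temporal constraint networks: from consistency to controllabilities. J. Exp. Theor. Artif. Intell. 11, 1999.
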